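\documentclass[a4paper,twoside,12pt]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\numberwithin{equation}{section}

\newcommand\bc{{\mathbb C}}
\newcommand\br{{\mathbb R}}
\newcommand\bz{{\mathbb Z}}
\newcommand\bp{{\mathbb P}}
\newcommand\Oc{{\mathcal O}}
\newcommand\Ic{{\mathcal I}}
\newcommand\Fc{{\mathcal F}}
\newcommand\mf{{\mathfrak m}}
\newcommand\nf{{\mathfrak n}}
\newcommand\qf{{\mathfrak q}}
\newcommand\Mf{{\mathfrak M}}

\DeclareMathOperator\lct{lct}
\DeclareMathOperator\gr{gr}
\DeclareMathOperator\ord{ord}
\DeclareMathOperator\spec{Spec}

\title[Newton polyhedra after stabilization]{Newton polyhedra after
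stabilization: complete intersections and the log canonical threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f\in\bc[[x_1,\dots,x_n]]$ have an isolated critical point and log
canonical threshold less than $1$. We determine when this threshold can be
read from a Newton polyhedron, if one may first add squares of new variables
and then change coordinates. This happens exactly when some valuations
computing the threshold have a complete intersection as graded ring, and
$2n-4$ squares are always enough. We deduce that for an explicit surface
singularity the Newton polyhedra of all stabilizations stay a fixed distance
away from the true value. We also prove a sharp inequality of Corti type for
the Milnor number.
\end{abstract}

\maketitle

\section{Introduction}

In two variables the log canonical threshold is given by a Newton polygon,
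provided the coordinates are well chosen. For functions this goes back to
Varchenko \cite{Va}, see also \cite{K}\cite{ACLM}. Cassou-Nogu\`es and Veys
proved it for arbitrary ideals \cite[\S6]{CV}, and obtained from it the
inequalities of \cite{Co} and \cite{dFEM} in dimension two. Varchenko also
showed that such coordinates need not exist in three variables.

There is a natural way to try to save the statement. Adding
$z_1^2+\dots+z_k^2$ to a function increases its minimal exponent, which
refines the log canonical threshold, by exactly $k/2$, and it makes many more
coordinate systems available. Examples of Varchenko's type are repaired in this
way (Example 1). Arnold asked whether every function even becomes
non-degenerate for its Newton polyhedron after such a stabilization \cite{Ar};
Stevens \cite{St} conjectured that it does not. To compute the threshold one
needs much less than non-degeneracy, namely a single supporting hyperplane in
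the right position. In this article we determine when such a hyperplane exists.

\smallskip
The difficulty is that the number of new variables is not bounded in advance.
We translate supporting hyperplanes into weighted embeddings of the original
smooth germ, which we call {\em presentations}, and we simplify presentations
by moving their weights. It follows that for a function of $n$ variables the
best Newton polyhedron among all stabilizations is reached with $2n-4$ squares
(Theorem \ref{squares}). A number of squares growing linearly with $n$ is
really needed.

\smallskip
The main result is a geometric interpretation. For an isolated singularity with
threshold less than $1$, some stabilization computes the threshold if and only
if there are log canonical places whose graded ring is a complete intersection
(Theorem \ref{main}). This condition can fail in three variables. With
$$q=xz-y^2,\qquad p=xq^2-2yz^2q+z^5,$$
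the threshold of
$$p^2+q^5+x^{11}$$
is $329/1100$, and Newton polyhedra do not even approximate it, whatever the
number of squares and whatever the coordinates (Theorem \ref{counterexample}).
So the two-variable theorem has no stable analogue in any dimension $n\geq3$.

Presentations also give a sharp lower bound for the Milnor number (Theorem
\ref{milnor}). We point out two limitations. Our criterion says nothing about
singularities with threshold $1$, and we obtain the bound in terms of the
threshold itself only when the criterion holds.

\smallskip
Several ingredients come from elsewhere. Introducing an auxiliary polynomial as
a new variable, at the price of two squares, is the basic device of \cite{St};
re-embedding by such polynomials goes back to Goldin and Teissier \cite{GT}.
Graded rings of log canonical places are central in the work of Li and Xu
\cite{LX}. Our counterexample is superisolated in the sense of Luengo
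\cite{Lu}. Its tangent cone belongs to a pencil of H.~Kashiwara \cite{Ka}, see
also \cite{FLMN}, and its choice was suggested by the degeneration of $\bp^2$
to $\bp(1,4,25)$ \cite{HP}.

\medskip
Section 2 contains the definitions and a first example. In section 3 we compute
the stable Newton exponent by means of presentations and we bound the number of
squares. The criterion is proved in section 4 and applied to the counterexample
in section 5. Section 6 concerns the Milnor number.

\medskip
\section{Newton exponents of a function}

\medskip
Throughout, $\Oc=\bc[[x_1,\dots,x_n]]$ with $n\geq2$, its maximal ideal is
$\mf$, and $f\in\mf^2$ has an isolated critical point. Two series are
{\em equivalent} if they differ by a change of coordinates.

\subsection{Newton polyhedra and stabilization}
Let $F=\sum c_aX^a\in\bc[[X_1,\dots,X_N]]$. For weights
$w=(w_1,\dots,w_N)\in\br_{\geq0}^N$ we put
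$$w(F)=\min\{w_1a_1+\dots+w_Na_N\mid c_a\neq0\},\qquad |w|=w_1+\dots+w_N,$$
with $w(0)=\infty$. We will use two evident rules.
\begin{itemize}
\item {\em Substitution.} If each $X_i$ is replaced by a series without
constant term and of weight at least $w_i$, the result has weight at least
$w(F)$.
\item {\em Truncation.} If $w'_i=\min(w_i,\Theta)$ for all $i$, then
$w'(F)\geq\min(w(F),\Theta)$.
\end{itemize}
When $F\neq0$ and $F(0)=0$, the {\em Newton exponent} of $F$ in the coordinates
$X$ is
$$\nu(F;X)=\min\{|w|\mid w(F)\geq1\}.$$
It equals $1/t$, where $(t,\dots,t)$ is the point where the diagonal enters the
Newton polyhedron of $F$. The minimum is attained at rational weights.

\begin{definition}
For $k\geq0$ let
$$\nu_k(f)=\inf_X\ \nu(f+z_1^2+\dots+z_k^2;X)-\frac k2,$$
where $X$ runs over all coordinate systems of $\bc[[x,z]]$. The {\em stable
Newton exponent} of $f$ is $\nu_\infty(f)=\inf_k\nu_k(f)$.
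\end{definition}

Giving weight $1/2$ to a new variable shows that $\nu_{k+1}(f)\leq\nu_k(f)$.

\begin{lemma}\label{attained}
For each $k$ the infimum defining $\nu_k(f)$ is attained.
\end{lemma}

\begin{proof}
Let $F=f+z_1^2+\dots+z_k^2$. Choose automorphisms $\varphi_m$ and weights $w^m$
such that $w^m(\varphi_mF)\geq1$ and $|w^m|$ tends to $\nu_k(f)+k/2$. We may
assume that $w^m$ converges to some $w$. Consider the coefficients of an
automorphism $\varphi$, together with the inverse of its Jacobian determinant
at the origin, as unknowns. The condition $w(\varphi F)\geq1$ is then a
countable system of polynomial equations: the coefficient of each monomial of
weight less than $1$ must vanish. Any finite subsystem is solved by $\varphi_m$
for $m$ large. As $\bc$ is uncountable, the whole system has a solution
\cite{La}.
\end{proof}

\subsection{Log canonical places}
A {\em divisorial valuation} is a valuation $v=c\ord_E$, where $c$ is a
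positive rational number and $E$ is a prime divisor on a regular modification
of $\spec\Oc$. Its log discrepancy is
$A(v)=c\,(1+\ord_E(dx_1\wedge\dots\wedge dx_n))$. The log canonical threshold
$\lct(f)$ is the minimum of the numbers $A(v)/v(f)$, and it can be computed on
any log resolution \cite{K}. It equals the minimal exponent of $f$ when it is
less than $1$.

We call $v$ a {\em log canonical place} of $f$ if $v(f)=1$ and $A(v)=\lct(f)$.
If $\lct(f)<1$, these places are centered at $\mf$, because the singularity is
isolated. If on some log resolution only one divisor attains the minimum, then
$f$ has only one log canonical place.

\begin{definition}
Let $v_1,\dots,v_s$ be divisorial valuations centered at $\mf$. Their {\em
graded ring} is $\bigoplus_\lambda\Fc^\lambda/\Fc^{>\lambda}$, where
$$\Fc^\lambda=\{g\in\Oc\mid v_i(g)\geq\lambda\text{ for all }i\}.$$
For a single valuation $v$ we denote it by $\gr_v\Oc$. It is a {\em complete
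intersection} if it is the quotient of a positively graded polynomial ring in
finitely many variables by a homogeneous regular sequence.
\end{definition}

Such a graded ring is always reduced.

\medskip
\noindent{\bf Example 1.}
Let $q_1,\dots,q_r$ be general quadratic forms, with $0<2r<n$. Take integers
$a\geq n$ and $b>2a$, and let $f$ be a general linear combination of generators
of
$$\Ic=(q_1,\dots,q_r)^a+\mf^b.$$
We principalize $\Ic$ by blowing up the origin, then the smooth variety
$\{q_1=\dots=q_r=0\}$ in the exceptional divisor, and then intersections of
exceptional components. By Bertini's theorem this is a log resolution of $f$.
An exceptional component has value $\alpha$ on $\mf$ and $2\alpha+\beta$ on
each $q_j$, for some $\alpha>0$ and $\beta\geq0$, and it gives the ratio
$$\frac{n\alpha+r\beta}{\min\big(a(2\alpha+\beta),\,b\alpha\big)}.$$
As $2r<n$, the ratio is minimal precisely when $a(2\alpha+\beta)=b\alpha$. So
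$f$ has only one log canonical place, and
$$\lct(f)=\frac{n-2r}{b}+\frac ra<1.$$

\medskip
\section{Computation of the stable Newton exponent}

\subsection{Presentations}

\begin{definition}
A {\em presentation} of $f$ with $r$ relations consists of
\begin{itemize}
\item the ring $S=\bc[[X_1,\dots,X_{n+r}]]$, with maximal ideal $\nf$, and
elements $h_1,\dots,h_r,\Phi$ of $\nf$,
\item an isomorphism $S/(h_1,\dots,h_r)\cong\Oc$ sending $\Phi$ to $f$,
\item non-negative rational numbers $w_1,\dots,w_{n+r}$ and $d_1,\dots,d_r$
such that $w(\Phi)\geq1$ and $w(h_j)\geq d_j$ for all $j$.
\end{itemize}
Its {\em cost} is $c=|w|-(d_1+\dots+d_r)$. The presentation is {\em critical}
if $\Phi\in\nf^2$, and {\em positive} if all $w_i$ are positive. It is {\em
reduced} if all $w_i\leq1$ and the variables can be named
$x_1,\dots,x_n,y_1,\dots,y_r$ in such a way that
$$h_j\in y_j+\nf^2\qquad\text{and}\qquad d_j<w(y_j).$$
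\end{definition}

Note that the linear parts of the $h_j$ are always linearly independent.

\begin{lemma}\label{reduce}
Any presentation can be replaced by a reduced one, without increasing the cost
or the number of relations. Critical presentations stay critical and positive
ones stay positive. If the linear parts of the $h_j$ are independent modulo the
variables of weight greater than $1/2$, then $w(y_j)\leq1/2$ for all $j$ in the
reduced presentation.
\end{lemma}

\begin{proof}
Order the relations so that $d_1\geq\dots\geq d_r$, and suppose that the linear
part of $h_i$ is a variable $y_i$ for each $i<j$. Subtracting multiples of
these $h_i$ from $h_j$, we arrange that the linear part $\ell$ of $h_j$
involves no such $y_i$; still $w(h_j)\geq d_j$. Among the variables occurring
in $\ell$ take one of least weight, and replace it by $y_j=\ell$, with the same
weight. This change does not affect the weight of any series. Under the last
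hypothesis of the lemma, $\ell$ involves a variable of weight at most $1/2$, so
that $w(y_j)\leq1/2$.

After $r$ steps we have $h_j\in y_j+\nf^2$ and $w(y_j)\geq d_j$ for all $j$,
and
\begin{equation}\label{cost}
c=\sum_{i=1}^nw(x_i)+\sum_{j=1}^r\big(w(y_j)-d_j\big).
\end{equation}
Truncate all $w_i$ and all $d_j$ at $1$. No term of (\ref{cost}) increases.

Suppose now that $w(y_j)=d_j$ for some $j$. The equation $h_j=0$ has a solution
$y_j=\psi$, with $\psi\in\nf^2$ a series in the other variables. It is the
limit of the sequence
$$\psi_0=0,\qquad\psi_{m+1}=(y_j-h_j)|_{y_j=\psi_m},$$
hence $w(\psi)\geq w(y_j)$ by the substitution rule. Substituting $\psi$ for
$y_j$ removes one variable and one relation, and preserves the cost, the
inequalities, and the linear parts of the other relations. We repeat this as
long as possible.
\end{proof}

The next two propositions say that critical presentations and Newton polyhedra
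of stabilizations carry the same information.

\begin{prop}\label{toNewton}
If $f$ has a reduced critical presentation with $r$ relations and cost $c$,
then $\nu_{2r}(f)\leq c$.
\end{prop}

\begin{proof}
Take new variables $\lambda_j$ of weight $1-d_j>0$, and put
\begin{equation}\label{lagrange}
F=\Phi+\lambda_1h_1+\dots+\lambda_rh_r.
\end{equation}
Then $F$ has weight at least $1$, and the sum of all weights is $c+r$. In the
coordinates $(x,h)$ of $S$ we write $\Phi=\tilde f(x)+\sum a_jh_j$. Here
$\tilde f$ is equivalent to $f$, and $a_j\in\nf$ because $\Phi\in\nf^2$. Hence
$F=\tilde f(x)+\sum(\lambda_j+a_j)h_j$ is equivalent to
$f+z_1^2+\dots+z_{2r}^2$.
\end{proof}

\begin{prop}\label{fromNewton}
For every $k$, the function $f$ has a reduced critical presentation of cost at
most $\nu_k(f)$, in which $w(y_j)\leq1/2$ for all $j$. If $f\in\mf^3$, there is
such a presentation with at most $k$ relations.
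\end{prop}

\begin{proof}
By Lemma \ref{attained} there are a series $F(X)$ equivalent to
$f+z_1^2+\dots+z_k^2$ and rational weights $w$ with $w(F)\geq1$ and
$|w|=\nu_k(f)+k/2$. All $w_i$ are at most $1$, by truncation. Write
$F_i=\partial F/\partial X_i$, so that $w(F_i)\geq1-w_i$.

Let $\rho$ be the rank of the Hessian matrix of $F$ at the origin. This matrix
is symmetric, so it has an invertible principal submatrix indexed by a set $G$
of $\rho$ elements. Denote by $X'$ the variables with index outside $G$. The
equations $F_i=0$, $i\in G$, have a unique solution $X_G=\psi(X')$ with
$\psi(0)=0$; put $f_0(X')=F(X',\psi)$. By the splitting lemma, including the
uniqueness of the residual part \cite[Theorem I.2.47]{GLS}, $f$ is equivalent
to the sum of $f_0$ and $\rho-k$ squares.

Split $G$ into
$$L=\{i\in G\mid w_i<1/2\}\qquad\text{and}\qquad H=\{i\in G\mid w_i\geq1/2\}.$$
No monomial $X_iX_j$ with $i,j\in L$ occurs in $F$. So the $L\times L$ block of
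the Hessian vanishes, and the $H\times L$ block must have rank $\#L$. Choose
$H_1\subset H$ such that the $H_1\times L$ block is square and invertible, and
let $H_2=H\setminus H_1$.

We construct a presentation of $f_0$. Its variables are the $X_i$ with
$i\notin H$, with their given weights, and new variables $Y_j$, $j\in H_2$, of
weight $1/2$. Denoting by a bar the restriction to $X_H=0$, we take as
relations
$$h_j=\overline{F_j}\quad(j\in H_1),\qquad
h_j=Y_j-\overline{F_j}\quad(j\in H_2),$$
with $d_j=1-w_j\leq1/2$. Their Jacobian matrix with respect to $(X_L,Y)$ is
invertible at the origin, so the quotient ring is $\bc[[X']]$. In particular
they determine a section $X_G=\varphi(X')$, on which $X_H=0$ and $F_j=0$ for
$j\in H_1$.

As the $G\times G$ block of the Hessian is invertible, the components of
$\varphi-\psi$ generate the same ideal $J$ of $\bc[[X']]$ as the series
$F_i(X',\varphi)$, $i\in G$. Taylor's formula at $\psi$ gives
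$f_0-F(X',\varphi)\in J^2$. Now $J$ is generated by the images of
$$g_i=\overline{F_i}\quad(i\in L)\qquad\text{and}\qquad
g_i=Y_i\quad(i\in H_2),$$
and all these lie in $\nf$ and have weight at least $1/2$. Therefore $f_0$ is
the image of a series
$$\Phi=\overline F+\sum_{i,j}b_{ij}(X')\,g_ig_j\in\nf^2$$
of weight at least $1$. Since $\rho=2\#H_1+\#H_2$, the cost is
$$\sum_{i\notin H}w_i+\frac{\#H_2}2-\sum_{j\in H}(1-w_j)
=|w|-\#H_1-\frac{\#H_2}2=|w|-\frac\rho2.$$

Adding to $\Phi$ the squares of $\rho-k$ new variables of weight $1/2$, we get
a critical presentation of $f$ of cost $\nu_k(f)$. It has $\#H\leq\rho$
relations, and $\rho=k$ when $f\in\mf^3$. We conclude by Lemma \ref{reduce},
whose last hypothesis holds since the variables $X_L$ and $Y$ have weight at
most $1/2$.
\end{proof}

\subsection{The number of squares}

\begin{prop}\label{shift}
A reduced critical presentation with $r\geq n-1$ relations can be replaced by
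one with fewer relations, without increasing the cost.
\end{prop}

\begin{proof}
Note that $r\geq1$. Let $\Theta$ be the largest weight of a variable. For
$\eta\geq0$ put
$$w_i^\eta=\min(w_i+\eta,\Theta),\qquad d_j^\eta=d_j+2\eta.$$
Take for $\eta$ the least value such that $d_j^\eta=w^\eta(y_j)$ for some $j$.
It is rational, and $d_j^\eta\leq w^\eta(y_j)\leq\Theta$ for all $j$. Every
monomial of $h_j-y_j$ has degree at least $2$, so by truncation
$$w^\eta(h_j-y_j)\geq\min(d_j+2\eta,\Theta)=d_j^\eta.$$
Also $w^\eta(\Phi)\geq w(\Phi)\geq1$. Thus we again have a presentation. At
least one variable kept its weight, so the cost increased by at most
$$(n+r-1)\eta-2r\eta\leq0.$$
Finally, the last step in the proof of Lemma \ref{reduce} removes every
relation with $d_j^\eta=w^\eta(y_j)$.
\end{proof}

\begin{theorem}\label{squares}
We have $\nu_\infty(f)=\nu_{2n-4}(f)$. This number is the least cost of a
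critical presentation of $f$, and it is the cost of a reduced critical
presentation with at most $n-2$ relations.
\end{theorem}

\begin{proof}
By Lemma \ref{reduce} and Proposition \ref{shift}, a critical presentation of
cost $c$ leads to a reduced one of cost at most $c$ with $r\leq n-2$ relations.
Proposition \ref{toNewton} gives $\nu_{2n-4}(f)\leq\nu_{2r}(f)\leq c$. By
Proposition \ref{fromNewton} we can start with $c\leq\nu_k(f)$, for any $k$.
This proves the first assertion, and taking $k=2n-4$ gives the others.
\end{proof}

We call a reduced critical presentation of cost $\nu_\infty(f)$ {\em optimal}.
In two variables the theorem says that stabilization never improves on the
Newton polygons of $f$ itself.

\begin{lemma}\label{weightone}
Consider a reduced presentation of cost $c<1$ in which some variable has weight
$1$. Then the cost can be lowered by changing only $w$ and $d$, and without
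decreasing any $w_i$.
\end{lemma}

\begin{proof}
Let $s\geq1$ be the number of variables of weight $1$. Multiply the other
weights and all $d_j$ by $1+\eta$, with $\eta>0$ rational and so small that
they stay below $1$. By truncation this is a presentation. Its cost is
$c+\eta(c-s)<c$.
\end{proof}

\begin{lemma}\label{positive}
If $\nu_\infty(f)<1$, then $0<w_i<1$ for all $i$ in every optimal presentation.
\end{lemma}

\begin{proof}
Lemma \ref{weightone} gives $w_i<1$. Suppose that exactly $m\geq1$ variables
have weight $0$, and let $V$ be the coordinate subspace on which all other
variables of the series $F$ in (\ref{lagrange}) vanish. The derivative of $F$
with respect to a variable of weight less than $1$ has positive weight, hence
it vanishes on $V$. As the critical point of $F$ is isolated, at least $m$
variables of $F$ have weight $1$. These can only be variables $\lambda_j$ with
$d_j=0$.

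Give the $m$ variables of weight $0$ a small rational weight $\eta>0$. Then
every $h_j\in y_j+\nf^2$ has weight at least $2\eta$, so we can replace each
$d_j=0$ by $2\eta$. The cost drops by at least $m\eta$, a contradiction.
\end{proof}

\noindent{\bf Example 1 {\rm (continued)}.}
Take $h_j=y_j-q_j$, with
$$w(x_i)=\frac1b,\qquad w(y_j)=\frac1a,\qquad d_j=\frac2b.$$
The function $f$ lifts to an element $\Phi$ of $(y)^a+(x)^b$. This is a reduced
critical presentation of cost $(n-2r)/b+r/a$. Hence
$\nu_{2r}(f)\leq\lct(f)$.

\medskip
\section{Geometric interpretation}

\medskip
We now attach valuations to a positive presentation. Let $\Fc^\lambda$ be the
image in $\Oc$ of $S_{\geq\lambda}=\{g\in S\mid w(g)\geq\lambda\}$, and let $B$
be the graded ring of this filtration. It is a quotient of the polynomial ring
$\bc[U]=\bc[U_1,\dots,U_{n+r}]$, where $U_i$ has degree $w_i$. Denote by
$h_j^*\in\bc[U]$ the part of weight $d_j$ of $h_j$, which may be zero. We have
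a surjection
\begin{equation}\label{surjection}
\bc[U]/(h_1^*,\dots,h_r^*)\longrightarrow B.
\end{equation}

Let $v$ be a divisorial valuation such that $v(X_i)\geq w_i$ for all $i$. Then
$v(\Fc^\lambda)\geq\lambda$, and in particular $v(f)\geq1$. The homogeneous
$g\in\bc[U]$ with $v(g(X))>\deg g$ span a prime ideal $\qf_v$. We say that $v$
{\em belongs to the presentation} if moreover $\dim\bc[U]/\qf_v=n$.

\begin{lemma}\label{discrepancy}
Let $v$ belong to a positive presentation of cost $c$. Then $A(v)\leq c$, with
equality if and only if the matrix $(\partial h_j^*/\partial U_i)$ has rank $r$
modulo $\qf_v$.
\end{lemma}

\begin{proof}
Choose a set $I$ of $n$ indices such that the $U_i$, $i\in I$, are
algebraically independent modulo $\qf_v$. Then $v(X_i)=w_i$ for $i\in I$, and
the classes of these $X_i$ in $\gr_v\Oc$ are algebraically independent. This
independence means that $\bigwedge_{i\in I}dX_i/X_i$ has a pole of order
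exactly $1$ along the divisor defining $v$. By Cramer's rule, the Jacobian
determinant of $(X_i)_{i\in I}$ with respect to coordinates of $\Oc$ is a unit
times the image of
$$\Delta=\det(\partial h_j/\partial X_i)_{1\leq j\leq r,\ i\notin I}.$$
Consequently
$$A(v)=\sum_{i\in I}w_i-v(\Delta).$$
The weight of $\Delta$ is at least $\sum_jd_j-\sum_{i\notin I}w_i$, and its
part of that weight is
$\Delta^*=\det(\partial h_j^*/\partial U_i)_{i\notin I}$. So $A(v)\leq c$, with
equality if and only if $\Delta^*\notin\qf_v$.

If $\Delta^*\notin\qf_v$, the rank is $r$. Conversely, if the rank is $r$, the
$dh_j^*$ span the conormal space of the variety of $\qf_v$ at its generic
point. The $dU_i$, $i\in I$, form a basis of the cotangent space there, hence
$\Delta^*\notin\qf_v$.
\end{proof}

\begin{prop}\label{rees}
Consider a positive presentation of cost $c$.

(1) Every irreducible component of $\spec B$ has dimension $n$, and it is
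defined by $\qf_v$ for some valuation $v$ belonging to the presentation. In
particular $\lct(f)\leq c$.

(2) Choose such valuations $v_1,\dots,v_s$, one for each component. If
$\lct(f)=c$, then they are log canonical places of $f$, their graded ring is
$B$, the sequence $h_1^*,\dots,h_r^*$ is regular, and (\ref{surjection}) is an
isomorphism.
\end{prop}

\begin{proof}
(1) Let $M$ be a common denominator of the $w_i$ and the $d_j$. Consider the
extended Rees algebras
$$P=\bigoplus_{m\in\bz}S_{\geq m/M}\,\tau^{-m}\qquad\text{and}\qquad
R=\bigoplus_{m\in\bz}\Fc^{m/M}\,\tau^{-m}.$$
They are generated over $S$ and over $\Oc$, respectively, by $\tau$ and the
elements $U_i=X_i\tau^{-Mw_i}$. The ring $R$ is a domain and a quotient of $P$,
and
$$P/\tau P=\bc[U],\qquad R/\tau R=B.$$
A minimal prime $\qf$ of $\tau R$ has height $1$ and lies over $\mf$. The
dimension formula for $\Oc\subset R$ gives $\dim R/\qf=n$. Take a discrete
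valuation of the fraction field of $R$ dominating $R_\qf$, normalized to have
value $1/M$ on $\tau$, and let $v$ be its restriction to $\Oc$. Then
$v(X_i)\geq w_i$ and $\bc[U]/\qf_v=R/\qf$. The residue field of $v$ therefore
has transcendence degree $n-1$ over $\bc$, so $v$ is divisorial, and it belongs
to the presentation. By Lemma \ref{discrepancy},
\begin{equation}\label{chain}
\lct(f)\leq\frac{A(v)}{v(f)}\leq A(v)\leq c.
\end{equation}

(2) If $\lct(f)=c$, then (\ref{chain}) consists of equalities for each $v_i$.
So the $v_i$ are log canonical places. By Lemma \ref{discrepancy}, the Jacobian
matrix of the $h_j^*$ has rank $r$ at every generic point of $\spec B$.

Let $\Mf=(\tau,U_1,\dots,U_{n+r})\subset P$. The local ring $P_\Mf$ is regular
of dimension $n+r+1$. Put $H_j=h_j\tau^{-Md_j}\in P$, so that $H_j$ reduces to
$h_j^*$ modulo $\tau$, and let
$$T=\spec P_\Mf/(H_1,\dots,H_r),\qquad T_0=\spec R_\Mf.$$
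These schemes agree where $\tau\neq0$. So $T_0$ is an irreducible component of
$T$, and any other component lies in $\{\tau=0\}$.

We claim that there is no other component. We use Grothendieck's connectedness
theorem \cite[Chapter 19]{BS}: the zero set of $r$ non-units of a regular local
ring of dimension $D$ cannot be disconnected by removing a closed subset of
dimension less than $D-r-1$. Here $D-r-1=n$. If $T$ were reducible, $T_0$ would
thus meet another component in a set of dimension at least $n$. This set lies
in $\spec B$, so it contains a generic point of $\spec B$. At that point
$\tau,H_1,\dots,H_r$ are part of a regular system of parameters of $P$, by the
rank condition. Hence $T$ is regular at a point lying on two components, which
is absurd.

It follows that the cone $\{h_1^*=\dots=h_r^*=0\}$ has the same underlying set
as $\spec B$. In particular it has dimension $n$, so it is a complete
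intersection. It is generically smooth, hence reduced, and (\ref{surjection})
is an isomorphism. Finally, let $g\in\Fc^\lambda\setminus\Fc^{>\lambda}$. Its
class in the reduced ring $B$ is non-zero on some component, so
$v_i(g)=\lambda$ for some $i$. Thus $\Fc$ is the filtration defined by
$v_1,\dots,v_s$.
\end{proof}

\begin{theorem}\label{main}
Let $f\in\bc[[x_1,\dots,x_n]]$ have an isolated critical point, and assume that
$\lct(f)<1$. Then $\lct(f)\leq\nu_\infty(f)$, and the following are equivalent.

(1) $\nu_\infty(f)=\lct(f)$.

(2) In suitable coordinates, the Newton exponent of
$f+z_1^2+\dots+z_{2n-4}^2$ is $\lct(f)+n-2$.

(3) There are log canonical places $v_1,\dots,v_s$ of $f$ whose graded ring is
a complete intersection.

(4) There are log canonical places $v_1,\dots,v_s$ of $f$ whose graded ring is
a complete intersection generated by at most $2n-2$ elements.
\end{theorem}

\begin{proof}
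The inequality is clear if $\nu_\infty(f)\geq1$. Otherwise take an optimal
presentation with at most $n-2$ relations. It is positive by Lemma
\ref{positive}, so Proposition \ref{rees} gives the inequality, and also shows
that (1) implies (4). Statements (1) and (2) are equivalent by Theorem
\ref{squares} and Lemma \ref{attained}. Clearly (4) implies (3).

Assume (3). Write the graded ring as $\bc[U_1,\dots,U_N]/(h_1^*,\dots,h_r^*)$,
with $\deg U_i=w_i>0$ and with a regular sequence $h_j^*$ of degrees $d_j$.
Lifting the generators gives a homomorphism $S=\bc[[X_1,\dots,X_N]]\to\Oc$. By
successive approximation in the weight, $S_{\geq\lambda}$ maps onto
$\Fc^\lambda$ for all $\lambda$, and the kernel is generated by series $h_j$
with initial forms $h_j^*$. The graded ring has dimension $n$, as in the proof
of Proposition \ref{rees}(1), so $N=n+r$. Since $f\in\Fc^1$, it has a lift
$\Phi$ of weight at least $1$. We have obtained a positive presentation; let
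$c$ be its cost.

The intersection of the primes $\qf_{v_i}$ is $(h_1^*,\dots,h_r^*)$. So one of
them, say $\qf_{v_1}$, is a minimal prime of this ideal, and $v_1$ belongs to
the presentation. As the ideal is radical, the Jacobian matrix has rank $r$
modulo $\qf_{v_1}$. Lemma \ref{discrepancy} gives $c=A(v_1)=\lct(f)$.

By Proposition \ref{rees}(1) no positive presentation has smaller cost. Hence
Lemma \ref{reduce} yields a reduced positive presentation of cost $c$, and by
Lemma \ref{weightone} all its weights are less than $1$. Then $\Phi$ has no
linear term, that is, the presentation is critical. Proposition \ref{toNewton}
gives $\nu_\infty(f)\leq c$, which proves (1).
\end{proof}

\begin{cor}\label{unique}
Assume moreover that $f$ has only one log canonical place $v$. Then
$\nu_\infty(f)=\lct(f)$ if and only if $\gr_v\Oc$ is a complete intersection.
In that case $\gr_v\Oc$ is generated by at most $2n-2$ elements.
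\end{cor}

\noindent{\bf Example 1 {\rm (continued)}.}
We now know that $\nu_{2r}(f)=\lct(f)$. Proposition \ref{rees}(2) gives
$$\gr_v\Oc=\bc[x_1,\dots,x_n,y_1,\dots,y_r]/(q_1,\dots,q_r),$$
and this ring needs $n+r$ generators. If $\nu_k(f)=\lct(f)$, Proposition
\ref{fromNewton} provides an optimal presentation with at most $k$ relations,
and then $\gr_v\Oc$ is generated by $n+k$ elements. So $\nu_k(f)>\lct(f)$ for
$k<r$. In particular no Newton polyhedron of $f$ itself computes the threshold,
and the number $2n-4$ in Theorem \ref{squares} cannot be replaced by anything
smaller than $\lfloor(n-1)/2\rfloor$.

\medskip
\section{A counterexample in three variables}

\begin{theorem}\label{counterexample}
Let $q=xz-y^2$ and $p=xq^2-2yz^2q+z^5$. Then
$$f=p^2+q^5+x^{11}\in\bc[[x,y,z]]$$
has an isolated critical point, and
$$\lct(f)=\frac{329}{1100}<\nu_\infty(f).$$
\end{theorem}

The proof rests on two lemmas. Blow up the origin, and consider the chart with
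coordinates $(x,s,u)$ given by
$$y=xs,\qquad z=x(s^2+e),\qquad\text{where } e=s^5+u.$$
In this chart $dx\wedge dy\wedge dz=x^2\,dx\wedge ds\wedge du$. We give
$x,s,u$ the weights $100,4,25$. Direct computation yields
\begin{equation}\label{chart}
\begin{aligned}
q&=x^2e,\\
xq-yz^2&=x^3(u-2s^3e-se^2),\\
yq-z^3&=x^3(su-3s^4e-3s^2e^2-e^3),
\end{aligned}
\end{equation}
with initial forms $x^2s^5$, $x^3u$ and $x^3su$. The identity
$xp=(xq-yz^2)^2+z^4q$ gives
$$p=x^5\big((u-2s^3e-se^2)^2+(s^2+e)^4e\big),$$
with initial form $x^5u^2$, because $(s^2+e)^4e$ has weight $52$. Therefore
\begin{equation}\label{total}
f=x^{10}\big(x+g(s,u)\big),\qquad
g=u^4+s^{25}+(\text{terms of weight}>100).
\end{equation}

\begin{lemma}\label{place}
The critical point of $f$ is isolated and $\lct(f)=329/1100$. The only log
canonical place of $f$ is the monomial valuation $v$ in $(x,s,u)$ with weights
$\frac1{1100}(100,4,25)$.
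\end{lemma}

\begin{proof}
Let $\Gamma$ be the curve $\{p^2+q^5=0\}$ of degree $10$ in the exceptional
divisor $E\cong\bp^2$, and let $Q=(1:0:0)$ be the origin of our chart. By
(\ref{total}), the germ of $\Gamma$ at $Q$ is reduced and irreducible, with
$\delta$-invariant $3\cdot24/2=36$. Since $p\equiv z^5$ modulo $q$, the conic
$\{q=0\}$ meets $\Gamma$ only in $Q$. So every component of $\Gamma$ passes
through $Q$, and $\Gamma$ is reduced and irreducible. Its arithmetic genus is
$36$, hence $Q$ is its only singular point.

The strict transform of $\{f=0\}$ is thus smooth and transversal to $E$ along
$\Gamma\setminus\{Q\}$. It is also smooth at $Q$, by (\ref{total}). So the
singularity is isolated.

At $Q$ the series $x+g$ is non-degenerate, and the only compact facet of its
Newton polyhedron carries the polynomial $x+s^{25}+u^4$. A toric modification
at $Q$ therefore completes a log resolution of $f$. The strict transform gives
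the ratio $1$. The divisor with weights $(\alpha,\beta,\gamma)$ gives the ratio
$$\frac{3\alpha+\beta+\gamma}{10\alpha+m},\qquad
m=\min(\alpha,25\beta,4\gamma);$$
this includes $E$, with weights $(1,0,0)$. As $m\leq\alpha$ and
$\frac{29}{100}<\frac3{10}$, we have
$$\frac{3\alpha+\beta+\gamma}{10\alpha+m}\geq
\frac{3\alpha+\frac{29}{100}m}{10\alpha+m}\geq
\frac{3+\frac{29}{100}}{11}=\frac{329}{1100}.$$
Both inequalities are equalities if and only if $\alpha=25\beta=4\gamma$.
\end{proof}

\begin{lemma}\label{six}
The algebra $\gr_v\Oc$ needs at least $6$ generators.
\end{lemma}

\begin{proof}
It is the subalgebra of $\bc[x,s,u]$ spanned by the initial forms of the
polynomials in $x,y,z$. A homogeneous polynomial of degree $d$ becomes $x^d$
times a polynomial in $s,u$. Hence $\gr_v\Oc=\bigoplus_dB_d$, where $B_d$ is
spanned by the initial forms of the homogeneous polynomials of degree $d$, and
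$\dim B_d=\binom{d+2}2$. From (\ref{chart}) and these dimensions we get
$$B_1=\langle x,xs,xs^2\rangle,\qquad
B_2=B_1B_1\oplus\langle x^2s^5\rangle.$$
In particular $B_1B_2\subset\bc[x,s]$, while $B_3$ contains $x^3u$ and $x^3su$.
So we need three generators in $B_1$, one in $B_2$ and two in $B_3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{counterexample}]
We have $\nu_\infty(f)\geq\lct(f)$ by Theorem \ref{main}. In case of equality,
Lemma \ref{place} and Corollary \ref{unique} would show that $\gr_v\Oc$ is
generated by $4$ elements, contradicting Lemma \ref{six}.
\end{proof}

\begin{remark}
(1) Adding a square increases both the minimal exponent and $\nu_\infty$ by
$1/2$. So in every dimension $n\geq3$ there is an isolated singularity whose
minimal exponent is strictly less than its stable Newton exponent.

(2) For a convenient non-degenerate function the minimal exponent equals the
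Newton exponent \cite{Sa}. Hence $f$ is not stably equivalent to any such
function, in line with the expectation of \cite{St}.
\end{remark}

\medskip
\section{The Milnor number}

\medskip
For an ideal $\Ic$ of finite codimension, the Hilbert-Samuel multiplicity is at
least $(n/\lct(\Ic))^n$ \cite{Co}\cite{dFEM}. Together with the results of
\cite{CKM}, this bounds the minimal exponent of $f$ from below by
$n/(2\mu(f)^{1/n})$, where $\mu(f)$ is the Milnor number. Homogeneous
singularities suggest the stronger bound $n/(1+\mu(f)^{1/n})$. We prove it for
the stable Newton exponent, when the latter is less than $1$.

\begin{theorem}\label{milnor}
If $\nu_\infty(f)<1$, then
$$\mu(f)\geq\Big(\frac n{\nu_\infty(f)}-1\Big)^n.$$
In particular $\lct(f)\geq n/(1+\mu(f)^{1/n})$ under the equivalent conditions
of Theorem \ref{main}. Equality holds when $f$ is homogeneous of degree greater
than $n$.
\end{theorem}

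\begin{proof}
By Proposition \ref{fromNewton} and Theorem \ref{squares} there is an optimal
presentation with $e_j:=w(y_j)\leq1/2$ for all $j$. Write $a_i=w(x_i)$, and
order the variables and the relations so that $a_1\leq\dots\leq a_n$ and
$d_1\leq\dots\leq d_r$. By Lemma \ref{positive} we have $0<a_i<1$.

We claim that $r\leq n$ and $a_j\leq d_j$ for all $j\leq r$. Fix $j$, and let
$l$ be the number of $a_i\leq d_j$ and $m\geq j$ the number of $d_i\leq d_j$.
At most $l+m$ variables have weight at most $d_j$. Raise their weights by a
small $\eta>0$. Then the $m$ numbers $d_i\leq d_j$ can be raised by $2\eta$,
since a monomial of weight $d_i$ in $h_i$ has degree at least $2$ and involves
only these variables. The cost increases by at most $(l-m)\eta$. Optimality
gives $l\geq m\geq j$, which is the claim.

Let $\phi(t)=(1-t)/t$. The derivative of the series $F$ in (\ref{lagrange})
with respect to a variable of weight $t$ has weight at least $1-t$. The
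weighted B\'ezout inequality therefore gives
$$\mu(f)=\mu(F)\geq\prod_{i=1}^n\phi(a_i)\prod_{j=1}^r
\frac{\phi(e_j)}{\phi(d_j)}.$$
Put $a_j'=a_j+e_j-d_j$ for $j\leq r$, and $a_i'=a_i$ for $i>r$. The numbers
$a_j'$ and $d_j$ lie between $a_j$ and $e_j$, and $a_j'+d_j=a_j+e_j$. As
$\log\phi$ is convex on $(0,1/2]$, we get
$\phi(a_j)\phi(e_j)\geq\phi(a_j')\phi(d_j)$. Thus
$$\mu(f)\geq\prod_{i=1}^n\phi(a_i'),\qquad\text{with}\qquad
\sum_{i=1}^na_i'=\nu_\infty(f)<1$$
by (\ref{cost}). Because $\phi(t)\phi(t')=1+(1-t-t')/(tt')$, this product is
minimal, for the given sum, when all $a_i'$ are equal. This proves the
inequality.

If $f$ is homogeneous of degree $d>n$, then $\nu_\infty(f)=\lct(f)=n/d$ and
$\mu(f)=(d-1)^n$.
\end{proof}

\begin{remark}
We do not know whether $\lct(f)\geq n/(1+\mu(f)^{1/n})$ for all isolated
singularities with $\lct(f)<1$. Theorem \ref{counterexample} shows that this
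does not follow from Theorem \ref{milnor}.
\end{remark}

\bigskip
\begin{thebibliography}{99}

\bibitem{Ar} {\sc V.I. Arnold}
\emph{Arnold's problems}, Springer, Berlin, 2004.

\bibitem{ACLM} {\sc E. Artal, P. Cassou-Nogu\`es, I. Luengo and A. Melle
Hern\'andez} \emph{On the log-canonical threshold for germs of plane curves},
Contemp. Math. 474 (2008), 1-14.

\bibitem{BS} {\sc M. Brodmann and R. Sharp}
\emph{Local cohomology}, Cambridge University Press, 1998.

\bibitem{CV} {\sc P. Cassou-Nogu\`es and W. Veys}
\emph{The Newton tree: geometric interpretation and applications to the motivic
zeta function and the log canonical threshold}, arXiv:1310.8260.

\bibitem{CKM} {\sc R. Cluckers, J. Koll\'ar and M. Musta\c t\u a}
\emph{The log canonical threshold and rational singularities}, preprint, 2022.

\bibitem{Co} {\sc A. Corti}
\emph{Singularities of linear systems and $3$-fold birational geometry}, in
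\emph{Explicit birational geometry of $3$-folds}, 259-312, Cambridge University
Press, 2000.

\bibitem{dFEM} {\sc T. de Fernex, L. Ein and M. Musta\c t\u a}
\emph{Multiplicities and log canonical threshold}, J. Alg. Geom. 13 (2004),
603-615.

\bibitem{FLMN} {\sc J. Fern\'andez de Bobadilla, I. Luengo, A. Melle
Hern\'andez and A. N\'emethi} \emph{Classification of rational unicuspidal
projective curves whose singularities have one Puiseux pair}, in \emph{Real and
complex singularities}, Trends Math., Birkh\"auser, 2007.

\bibitem{GT} {\sc R. Goldin and B. Teissier}
\emph{Resolving singularities of plane analytic branches with one toric
morphism}, in \emph{Resolution of singularities}, Progr. Math. 181,
Birkh\"auser, 2000.

\bibitem{GLS} {\sc G.-M. Greuel, C. Lossen and E. Shustin}
\emph{Introduction to singularities and deformations}, Springer, Berlin, 2007.

\bibitem{HP} {\sc P. Hacking and Y. Prokhorov}
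\emph{Smoothable del Pezzo surfaces with quotient singularities}, Compos. Math.
146 (2010), 169-192.

\bibitem{Ka} {\sc H. Kashiwara}
\emph{Fonctions rationnelles de type $(0,1)$ sur le plan projectif complexe},
Osaka J. Math. 24 (1987), 521-577.

\bibitem{K} {\sc J. Koll\'ar}
\emph{Singularities of pairs}, Proc. Sympos. Pure Math. 62, Part 1 (1997),
221-287.

\bibitem{La} {\sc S. Lang}
\emph{Hilbert's Nullstellensatz in infinite-dimensional space}, Proc. Amer.
Math. Soc. 3 (1952), 407-410.

\bibitem{LX} {\sc C. Li and C. Xu}
\emph{Stability of valuations and Koll\'ar components}, J. Eur. Math. Soc. 22
(2020), 2573-2627.

\bibitem{Lu} {\sc I. Luengo}
\emph{The $\mu$-constant stratum is not smooth}, Invent. Math. 90 (1987),
139-152.

\bibitem{Sa} {\sc M. Saito}
\emph{Exponents and Newton polyhedra of isolated hypersurface singularities},
Math. Ann. 281 (1988), 411-417.

\bibitem{St} {\sc J. Stevens}
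\emph{Conjectures on stably Newton degenerate singularities}, Arnold Math. J. 7
(2021), 441-465.

\bibitem{Va} {\sc A.N. Varchenko}
\emph{Newton polyhedra and estimation of oscillating integrals}, Funct. Anal.
Appl. 10 (1976), 175-196.

\end{thebibliography}
\end{document}
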